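\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sp}{\mathscr{S}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\saw}{saw}
\DeclareMathOperator{\sign}{sign}

\begin{document}
\title{Symmetric Reeb flows with finitely many closed orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that a nondegenerate star-shaped hypersurface in $\C^n$ which is preserved by the $k$th roots of unity, for some even $k\ge4$, carries either exactly $n$ or infinitely many closed characteristics. No convexity or index hypothesis is made. This settles the multiplicity conjecture and the $n$-or-infinity conjecture for nondegenerate contact forms on the corresponding lens spaces. Under central symmetry alone, more than $n$ symmetric closed characteristics force infinitely many. The argument follows the torsion in a Borel equivariant cohomology for the antipodal map, taken over a polynomial ring.
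\end{abstract}
\maketitle

\section{Introduction}

Let $\Sigma\subset\C^n$ be a smooth star-shaped hypersurface, and let $H$ be the positively $2$-homogeneous function equal to $1$ on $\Sigma$. The flow $\phi^t$ of $i\nabla H$ restricts to the Reeb flow of $\Sigma$. A \emph{closed orbit} will mean an embedded circle, and its \emph{period} is its minimal period. We call $\Sigma$ \emph{nondegenerate} if no linearized return map has a root of unity as an eigenvalue. An irrational ellipsoid is nondegenerate and has $n$ closed orbits. This paper addresses a long-standing question:

\emph{If $\Sigma$ has finitely many closed orbits, must it have exactly $n$?}

The lower bound is the \emph{multiplicity conjecture}, and the upper bound is the Reeb version of the \emph{Hofer--Zehnder conjecture}. We prove both for nondegenerate hypersurfaces with a rotational symmetry.

\begin{theorem}\label{thm:main}
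Let $k\ge4$ be even, and let $\Sigma$ be nondegenerate and invariant under multiplication by $e^{2\pi i/k}$. Then $\Sigma$ has either exactly $n$ or infinitely many closed orbits. In the first case, $\phi^{A/k}(z)=e^{2\pi i/k}z$ for every point $z$ on a closed orbit of period $A$.
\end{theorem}

\begin{remark}
Contact forms on the standard lens space $S^{2n-1}/(\Z/k\Z)$ correspond to such hypersurfaces. Thus \emph{every} nondegenerate contact form on this lens space has exactly $n$ or infinitely many closed Reeb orbits.
\end{remark}

A large part of the argument needs only central symmetry. A closed orbit $y$ is \emph{symmetric} if $-y=y$.

\begin{theorem}\label{thm:central}
Let $\Sigma=-\Sigma$ be nondegenerate with finitely many closed orbits. Let $y_1,\dots,y_r$ be the symmetric ones, with periods $A_1,\dots,A_r$. Then:
\begin{enumerate}
\item $1\le r\le n$, and $A_a/A_b$ is irrational for $a\ne b$,
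\item the $l$th iterate of $y_a$ has Conley--Zehnder index $r-1+2\sum_b\fl{lA_a/A_b}$,
\item if $r=n$, there are no other closed orbits.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:shortest}
By (2), the shortest symmetric orbit has index $r+1$. So a nondegenerate centrally symmetric $\Sigma$ has $n$ or infinitely many closed orbits as soon as this \emph{one} orbit has index at least $n+1$. We do not know how to exclude $r<n$ using central symmetry alone, and we prove nothing about degenerate or non-symmetric hypersurfaces.
\end{remark}

\subsection{Multiplicity of closed orbits}

For $n=2$ the question is settled, by \cite{HWZ} in the convex case and by \cite{CHHL} in general. In higher dimensions, convex hypersurfaces have at least $\fl{n/2}+1$ closed orbits, and at least $n$ if they are nondegenerate \cite{LZ} or centrally symmetric \cite{LLZ}. In the nondegenerate case, convexity was weakened to index conditions in \cite{GK,DLLW,GGM}.

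The strongest results we know are due to \c{C}ineli, Ginzburg and G\"urel \cite{CGG}. They assume \emph{dynamical convexity}, meaning that every periodic orbit has index at least $n+1$. They prove that there are then at least $n$ closed orbits, and exactly $n$ or infinitely many if $\Sigma$ is also nondegenerate and centrally symmetric. Remark~\ref{rem:shortest} strengthens the latter result. In Theorem~\ref{thm:main}, dynamical convexity of the finite case is a conclusion.

Without index hypotheses, the best lower bounds known to us are two closed orbits for nondegenerate $\Sigma$ \cite{A+}, and one invariant orbit for $\Sigma$ with a free linear cyclic symmetry \cite{ALM}. To our knowledge, the $n$-or-infinity dichotomy was not known for all nondegenerate forms on any lens space of dimension greater than three.

\subsection{Equivariant cohomology of the flow}\label{sec:setup}

For the rest of the paper $k\ge2$ is even, $\zeta=e^{2\pi i/k}$, and $\Gamma$ is the group generated by $\zeta$. We assume that $\Sigma$ is nondegenerate, is $\Gamma$-invariant, and has finitely many closed orbits. Cohomology has coefficients in $\F=\Z/2\Z$. For $g\in\Gamma$ put
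\[
\Sp^g=\{t\in\R:\phi^t(z)=gz\text{ for some }z\in\Sigma\},\qquad \Sp=\textstyle\bigcup_g\Sp^g.
\]
The set $\Sp$ is discrete, and $2\Sp\subset\Sp=-\Sp$. Times outside $\Sp$ are called \emph{generic}.

Cant and Sampietro Christ \cite{CS} show that a Floer-type cohomology in $\C^n$ whose ordinary version vanishes can survive if one makes it Borel equivariant for the antipodal map and works over the polynomial ring $\F[e]$. We use a similar equivariant cohomology for the maps $g^{-1}\phi^t$, with generating functions in place of pearl complexes. For generic $t$ we obtain a graded $\F[e]$-module $M^g(t)$ of rank one. It has two numerical invariants:
\begin{itemize}
\item an integer $\nu^g(t)$ recording the degree of its free generator,
\item the dimension $N^g(t)$ of its torsion submodule.
\end{itemize}
Both are constant on intervals which miss $\Sp^g$. The integer $\nu^1$ is a version of Givental's nonlinear Maslov index \cite{Gi}.

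\subsection{Two properties of the torsion}

The free part controls the torsion:

\begin{theorem}\label{thm:bounded}
Each $N^g$ is bounded on the set of generic $t>0$.
\end{theorem}

On the other hand, torsion accumulates when time is doubled:

\begin{theorem}\label{thm:smith}
If $g\in\Gamma$ and $2t$ is generic, then
\[
N^{g^2}(2t)\ge N^g(t)+N^{-g}(t)+\bigl|\nu^{g^2}(2t)-\nu^g(t)-\nu^{-g}(t)\bigr|.
\]
\end{theorem}

\begin{remark}
It is essential that \emph{both} square roots $\pm g$ appear, and this resembles the phenomenon in \cite{CS}. The proof uses a linear involution of a real projective space. If $u$ is its equivariant parameter, the equivariant cohomology is $\F[e,u]/(e^{d_+}(e+u)^{d_-})$. The two square roots correspond to the points $e=0$ and $e=u$. Over $\F(u)[[e]]$ the element $e+u$ would be a unit and the second point would be lost, just as the class $e^2+F$ of \cite{CS} becomes a unit after completion.
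\end{remark}

\begin{remark}
Playing a Smith inequality against a uniform bound is Shelukhin's strategy \cite{Sh} for Hamiltonian diffeomorphisms. Allais \cite{Al} carried it out with generating functions. Our proof of Theorem~\ref{thm:bounded} adapts the product argument of \cite{KS,Sh,Al}. For Reeb flows, Smith inequalities are combined with a boundedness statement and recurrence in \cite{CGG}. What we add is the use of the twisted modules $M^g$, and the averaging argument of \S\ref{sec:lower}.
\end{remark}

\subsection{Main technical result}

Write $\mathcal N(t)=\sum_{g\in\Gamma}N^g(t)$.

\begin{theorem}\label{thm:intervals}
There is an open interval $I\subset(0,\infty)$, disjoint from $\Sp$, such that for all $p\ge0$ and all generic $t\in2^pI$:
\begin{enumerate}
\item $\mathcal N(t)$ is the maximum of $\mathcal N$ over positive generic times,
\item $N^\zeta(t)=0$ if $p\ge1$,
\item $\nu^1(2t)=\nu^1(t)+\nu^{-1}(t)$ if $2t$ is generic.
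\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:intervals} using Theorems \ref{thm:bounded} and \ref{thm:smith}]
Sum the inequality of Theorem~\ref{thm:smith} over the pairs $\{\pm g\}$. Since $k$ is even, $\zeta$ is not a square in $\Gamma$. Hence
\[
\mathcal N(2t)\ge\mathcal N(t)+N^\zeta(2t)+|\nu^1(2t)-\nu^1(t)-\nu^{-1}(t)|.
\]
By Theorem~\ref{thm:bounded}, $\mathcal N$ attains its maximum on some open interval $I$ disjoint from $\Sp$. The three claims follow by induction on $p$.
\end{proof}

The intervals $2^pI$ become arbitrarily long, so they see every closed orbit. We use this to prove Theorem~\ref{thm:central} and the following lower bound.

\begin{theorem}\label{thm:lower}
Suppose $k\ge4$. Each symmetric orbit $y_a$ is $\Gamma$-invariant. If $\beta_a\in(0,1)$ is defined by $\phi^{\beta_aA_a}(z)=\zeta z$ for $z\in y_a$, then
\[
\textstyle\sum_{a=1}^r(1-2\beta_a)\ge n(1-2/k).
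\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main} using Theorems \ref{thm:central} and \ref{thm:lower}]
Suppose there are finitely many closed orbits. Since $\zeta^k=1$, each $\beta_a$ is a multiple of $1/k$, so $1-2\beta_a\le1-2/k$. As $1-2/k>0$, Theorem~\ref{thm:lower} gives $r\ge n$. By Theorem~\ref{thm:central}, $r=n$ and there are no other closed orbits. Equality then forces $\beta_a=1/k$ for all $a$.
\end{proof}

\subsection{Further questions}

Can $r<n$ occur in Theorem~\ref{thm:central}? The inequality of Theorem~\ref{thm:lower} reads $0\ge0$ when $k=2$, so something else is needed.

Does Theorem~\ref{thm:main} hold for odd $k$? One would work in odd characteristic, where even iterates of some orbits contribute nothing to cohomology.

\subsection{Outline of the rest of the paper}

The modules are constructed in \S\ref{sec:construction}, which also contains the proofs of Theorems~\ref{thm:bounded} and \ref{thm:smith}. Theorems~\ref{thm:central} and \ref{thm:lower} are proved in \S\ref{sec:central} and \S\ref{sec:lower}. Appendix~\ref{sec:index} collects the facts about indices.

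\section{Equivariant cohomology and the proofs of Theorems \ref{thm:bounded} and \ref{thm:smith}}\label{sec:construction}

We attach a module to a homogeneous function in \S\ref{sec:conical}, and apply this to generating functions in \S\ref{sec:gf}. Products and Morse theory are treated in \S\ref{sec:products} and \S\ref{sec:crossing}.

\subsection{Conical functions}\label{sec:conical}

Let $E$ be a finite-dimensional real vector space. A $C^1$ function $F:E\to\R$ is \emph{conical} if $F(sv)=s^2F(v)$ for all $s\in\R$. It is \emph{regular} if it has no critical point other than the origin. Let $U(F)\subset\PP(E)$ be the open set where $F>0$, and define
\[
M(F)=H^*_{\Z/2}(E,\{F>0\}),
\]
using the antipodal action. This is equivariant cohomology with supports in $\{F\le0\}$. It is a module over $H^*_{\Z/2}(E)=\F[e]$, where $\deg e=1$, and there is an exact sequence
\begin{equation}\label{eq:les}
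\cdots\to H^{*-1}(U(F))\to M(F)\to\F[e]\to H^*(U(F))\to\cdots.
\end{equation}
Since $e$ is nilpotent on $H^*(U(F))$, the image of $M(F)$ in $\F[e]$ is an ideal $(e^d)$, and the kernel is the torsion submodule. Let $N(F)$ be the dimension of this kernel.

The \emph{height} of a homogeneous element is $\frac12\dim E$ minus its degree. Put $\nu(F)=\frac12\dim E-d$. Non-torsion elements then exist exactly in the heights $\nu(F),\nu(F)-1,\dots$. We note three facts.

\begin{itemize}
\item If $F$ is a quadratic form, then $U(F)$ retracts to the projectivization of a maximal positive subspace. So $N(F)=0$ and $d$ is the positive index.
\item If $F\ge F'$, restriction gives a \emph{monotone map} $M(F)\to M(F')$. It commutes with the maps to $\F[e]$, so $\nu(F)\le\nu(F')$.
\item In a $C^1$ family of regular conical functions over a convex set, the pairs $(\PP(E),U(F))$ form a fibre bundle. The module of the total space therefore restricts isomorphically to that of each fibre. The resulting \emph{continuation isomorphisms} commute with all the operations below, since these can be performed on total spaces.
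\end{itemize}

\begin{lemma}\label{lem:duality}
If $F$ is regular, then $N(F)$ is finite, $\nu(-F)=-\nu(F)$, and
\[
\dim H^*(U(\pm F))=\tfrac12\dim E\mp\nu(F)+N(F).
\]
\end{lemma}

\begin{proof}
By Euler's identity, the zero set of $F$ in $\PP(E)$ is a regular hypersurface. So $U(\pm F)$ are the interiors of compact manifolds with a common boundary. The formula for $U(F)$ follows from \eqref{eq:les}. The map $H^*(\PP(E),U(F))\to H^*(\PP(E))$ has rank $\dim E-d$ and a kernel of dimension $N(F)$. Lefschetz duality identifies it with $H_*(U(-F))\to H_*(\PP(E))$, which gives the other claims.
\end{proof}

\subsection{Generating functions}\label{sec:gf}

We use the standard midpoint generating functions; see \cite{Gi,Th,Al}. Let $\omega(u,v)=\langle iu,v\rangle$, with the real inner product. Since $\nabla H$ is Lipschitz, there is $\delta>0$ such that $z\mapsto w=(z+\phi^tz)/2$ is a bi-Lipschitz homeomorphism for $|t|<\delta$. There is then a unique conical function $f_t$ on $\C^n$ with
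\[
\phi^tz-z=i\nabla f_t(w).
\]
It is $\Gamma$-invariant and smooth away from the origin. It satisfies $f_{-t}=-f_t$ and the Hamilton--Jacobi equation $\partial_tf_t(w)=H(z)$. Hence there are constants $0<c_1<c_2$ with
\begin{equation}\label{eq:pinch}
c_1t|w|^2\le f_t(w)\le c_2t|w|^2\qquad(0\le t<\delta).
\end{equation}

Let $m$ be even. Define $E^g_m$ to be the space of sequences $(v_j)_{j\in\Z}$ in $\C^n$ with $v_{j+m}=gv_j$. When $g=1$ we divide by the \emph{alternating} sequences $v_j=(-1)^jc$. An element of $E^g_m$ is determined by its midpoints $w_j=(v_j+v_{j+1})/2$. For $\bt\in(-\delta,\delta)^m$ set
\begin{equation}\label{eq:F}
F^g_\bt(v)=\sum_{j=1}^m\Bigl(\tfrac12\omega(v_j,v_{j+1})-f_{t_j}(w_j)\Bigr).
\end{equation}
When $g=1$, adding an alternating sequence does not change this expression. So $F^g_\bt$ is a conical function on $E^g_m$ in all cases.

Extend $\bt$ periodically and put $z_j=w_j-\frac i2\nabla f_{t_j}(w_j)$. The critical point equation for \eqref{eq:F} is
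\[
w_{j+1}-\tfrac i2\nabla f_{t_{j+1}}(w_{j+1})=w_j+\tfrac i2\nabla f_{t_j}(w_j),
\]
that is, $z_{j+1}=\phi^{t_j}z_j$. Thus critical points correspond bijectively to solutions of $\phi^tz=gz$, where $t=\sum t_j$. In particular $F^g_\bt$ is regular for $t\notin\Sp^g$.

The tuples with a given sum form a convex set. By continuation, $M(F^g_\bt)$ depends only on $m$ and on $t\notin\Sp^g$, and we denote it by $M^g_m(t)$. The pairs of tuples $\bt\le\bt'$ with given sums also form a convex set, so there are well-defined monotone maps $M^g_m(t)\to M^g_m(t')$ for $t\le t'$. These are isomorphisms if $[t,t']$ misses $\Sp^g$.

\subsection{Products}\label{sec:products}

Let $v\in E^g_m$ and $v'\in E^1_l$. Choose the representative of $v'$ with $v'_1=gv_1$, and form $(v_1,\dots,v_m,v'_1,\dots,v'_l)\in E^g_{m+l}$. In terms of midpoints this is just concatenation. It embeds $E^g_m\times E^1_l$ as a subspace of codimension $2n$, on which $F^g_{\bt\bt'}=F^g_\bt+F^1_{\bt'}$.

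Given classes supported in $\{F^g_\bt\le0\}$ and $\{F^1_{\bt'}\le0\}$, take their cross product, apply the Thom isomorphism of this subspace, and enlarge the support. This defines an associative $\F[e]$-bilinear product
\[
M(F^g_\bt)\times M(F^1_{\bt'})\to M(F^g_{\bt\bt'}),
\]
which commutes with monotone maps. On the images in $\F[e]$ it is the usual product multiplied by $e^{2n}$. So non-torsion elements of heights $h$ and $h'$ have a non-torsion product of height $h+h'-n$.

The function $F^1_{(0,0)}$ vanishes identically on $E^1_2\cong\C^n$. Its module is $\F[e]$, generated by an element $\one$ of height $n$.

\begin{lemma}\label{lem:unit}
Multiplication by $\one$ is a height-preserving isomorphism from $M(F^g_\bt)$ to $M(F^g_{(\bt,0,0)})$.
\end{lemma}

\begin{proof}
If $g=1$, normalize $v_1=0$. Use coordinates $(v,X,Y)$ on $E^g_{m+2}$, where $v\in E^g_m$, $X=v_{m+1}-gv_1$ and $Y=v_{m+2}$. Then
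\[
F^g_{(\bt,0,0)}=\tilde F(v,X)+\tfrac12\omega(X,Y),\qquad\tilde F(v,0)=F^g_\bt(v),
\]
and $E^g_m\times E^1_2$ is the subspace $X=0$. Let $Z=\{F^g_\bt\le0\}$. By the Thom isomorphism, it suffices to show that the inclusion of $\{F^g_{(\bt,0,0)}>0\}$ into the complement of $Z\times0\times\C^n$ is an equivariant homotopy equivalence. Forgetting $Y$ maps each of these open sets onto the complement of $Z\times0$, with convex fibres. This proves the claim.
\end{proof}

Hence the invariants $N^g(t)$ and $\nu^g(t)$ of $M^g_m(t)$ do not depend on $m$. We omit $m$ when it does not matter. Let $A_*$ be the least positive element of $\Sp$.

\begin{lemma}\label{lem:basic}
Assume that all times displayed are generic.
\begin{enumerate}
\item For $0<t<A_*$ we have $N^g(t)=0$, $\nu^1(t)=n$, and $\nu^g(t)=0$ if $g\ne1$.
\item $\nu^1(-t)=-\nu^1(t)$ and $\nu^1(s+t)\ge\nu^1(s)+\nu^1(t)-n$.
\item $\nu^1(t)\to\infty$ as $t\to\infty$.
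\item If $t>0$ and $t'\ge c_2t/c_1$, the map $M^1(t)\to M^1(t')$ kills torsion.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), take $m=2$ and $t$ small. If $g=1$, the function is $-2f_{t/2}\le0$ on $\C^n$. If $g\ne1$, continue to $t=0$. There the function is $\frac12\omega(v_1-gv_1,v_2)$, a nondegenerate form of signature zero.

For (2), the reflection $v_j\mapsto v_{-j}$ takes $F^1_\bt$ to $-F^1_{-\bt}$ when $\bt$ is a constant tuple, so Lemma~\ref{lem:duality} applies. The inequality comes from the product.

Now let $Q_\epsilon=\sum_j(\frac12\omega(v_j,v_{j+1})-\epsilon|w_j|^2)$ on $E^1_m$. For constant tuples with sums $t$ and $t'$, the bounds \eqref{eq:pinch} give
\[
Q_{c_1t/m}\ge F^1_\bt\ge Q_{c_2t/m}\ge F^1_{\bt'}.
\]
So the map in (4) factors through a torsion-free module. The form $Q_\epsilon$ is diagonal in the Fourier modes $v_j=e^{2\pi ijl/m}c$ with $|l|<m/2$, and has the sign of $\tan(\pi l/m)-\epsilon$ on the $l$th mode. Hence $\nu(Q_\epsilon)=n+2nL$, where $L$ counts the $0<l<m/2$ with $\tan(\pi l/m)\le\epsilon$. Taking $\epsilon=c_1t/m$ and $m$ large gives $L\ge c_1t/\pi-1$, which proves (3).
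\end{proof}

For generic $s>0$, let $\one_s\in M^1_l(s)$ be the image of $\one^{l/2}$ under the monotone map from the zero tuple. It is a non-torsion element of height $n$.

\begin{lemma}\label{lem:factor}
Let $0<\epsilon<A_*$ and $0<c\le C$. Suppose that $x\in M^1(\epsilon-t)$ and $x'\in M^1(t-\epsilon+c)$ are such that $xx'\in M^1(c)$ maps to $\one_C\in M^1(C)$. Assume that the times above, as well as $t$, $t+c$ and $t+C$, are generic. Then, for $m$ large, the map $M^g_m(t)\to M^g_m(t+C)$ kills torsion.
\end{lemma}

\begin{proof}
Let $\xi\in M^g(t)$ be torsion. Then $\xi x$ is torsion in $M^g(\epsilon)$, so it vanishes by Lemma~\ref{lem:basic}(1). Thus $\xi(xx')=0$, and so $\xi\one_C=0$. But $\xi\one_C$ is the image of $\xi\one^{l/2}$ under the monotone map, where $l$ is the length of the tuple used for $xx'$. By Lemma~\ref{lem:unit}, every torsion element for tuples of the enlarged length has the form $\xi\one^{l/2}$.
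\end{proof}

\subsection{Crossing a closed orbit}\label{sec:crossing}

Let $T>0$ lie in $\Sp^g$, and let $T^\pm$ be generic times just above and below $T$. A \emph{circle at level $T$} is a component $\gamma$ of
\[
\{z\in\Sigma:\phi^Tz=gz\}/\pm1.
\]
It comes either from a symmetric orbit or from a pair $\pm y$ of non-symmetric orbits.

Use the constant tuple with sum $T$. The function $F^g_\bt$ is smooth near the corresponding critical points, since all $w_j$ are non-zero there. The kernel of its Hessian is isomorphic to $\ker(g^{-1}d\phi^T-1)$. By nondegeneracy this kernel is spanned by the radial direction and the flow direction. Let $d_\gamma$ be the positive index of the Hessian, and put
\[
\mu(\gamma)=-\tfrac12\sign(d^2F^g_\bt)=\tfrac12\dim E^g_m-1-d_\gamma.
\]
This is a Robbin--Salamon index; see Lemma~\ref{lem:rs}.

\begin{lemma}\label{lem:crossing}
Let $J=\nu^g(T^+)-\nu^g(T^-)$.
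\begin{enumerate}
\item $0\le J\le2$.
\item If $J=2$, some circle $\gamma$ at level $T$ comes from a symmetric orbit and has $\mu(\gamma)=\nu^g(T^+)-1$.
\item If $N^g(T^-)=N^g(T^+)=0$, there is exactly one circle at level $T$, and $J=2$.
\item The kernel of $M^g(T^-)\to M^g(T^+)$ has dimension at most twice the number of circles at level $T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $F_t$ for the function of the constant tuple with sum $t$, and $U_\pm=U(F_{T^\pm})$. We have $\partial_tF_t<0$ away from the origin. So the equation $F_t=0$ defines $t$ as a $C^1$ function $\tau$ on the region of $\PP(E^g_m)$ between the two zero sets. Its critical set is the union of the circles at level $T$. Near them $\tau$ is smooth, and its Hessian is a positive multiple of the form induced by $d^2F_T$. Morse--Bott theory for $-\tau$ gives an isomorphism of $\F[e]$-modules
\[
K:=H^*(U_-,U_+)\cong\textstyle\bigoplus_\gamma H^{*-d_\gamma}(\gamma).
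\]
Thus $e^2K=0$. Moreover $e$ acts non-trivially on the summand of $\gamma$ exactly when $\gamma$ is non-contractible in $\PP(E^g_m)$, that is, when it comes from a symmetric orbit. The exact sequence of the triple reads
\[
\cdots\to M^g(T^-)\to M^g(T^+)\to K\to\cdots,
\]
which proves (4).

Let $\xi\in M^g(T^+)$ be non-torsion of height $\nu^g(T^+)$. Then $e^2\xi$ comes from $M^g(T^-)$, which proves (1). If $J=2$, then $e\xi$ does not come from $M^g(T^-)$, so its image in $K$ is non-zero. Hence $\deg\xi=d_\gamma$ for a circle $\gamma$ coming from a symmetric orbit, which proves (2). In case (3) the two modules are ideals of $\F[e]$, so $\dim K=J\le2$. Since $K\ne0$, the claim follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:bounded}}

Using Lemma~\ref{lem:basic}(3), fix a generic $c>0$ with $\nu^1(c)\ge3n$. Fix also a generic $C\ge c_2c/c_1$, and $0<\epsilon<A_*$. Since $N^g$ is locally constant, we may perturb $t>0$ so that all times below are generic. By Lemma~\ref{lem:basic}(2),
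\[
\nu^1(\epsilon-t)=-\nu^1(t-\epsilon),\qquad\nu^1(t-\epsilon+c)\ge\nu^1(t-\epsilon)+2n.
\]
So there are non-torsion elements $x\in M^1(\epsilon-t)$ and $x'\in M^1(t-\epsilon+c)$ whose heights add up to $2n$. Then $xx'$ is non-torsion of height $n$, so $xx'-\one_c$ is torsion. By Lemma~\ref{lem:basic}(4), $xx'$ maps to $\one_C$.

Lemma~\ref{lem:factor} now shows that $M^g(t)\to M^g(t+C)$ kills torsion. By Lemma~\ref{lem:crossing}(4), $N^g(t)$ is at most twice the number of circles at levels in $[t,t+C]$. A closed orbit of period $A$ accounts for at most $1+C/A$ of them. There are finitely many closed orbits, so this bound is independent of $t$.\hfill$\square$

\subsection{Proof of Theorem \ref{thm:smith}}

Let $\bt$ be the constant tuple of length $m$ and sum $t$, and let $F=F^{g^2}_{\bt\bt}$ on $E=E^{g^2}_{2m}$. The formula $(\rho v)_j=g^{-1}v_{j+m}$ defines a linear involution of $E$, which preserves $F$ because $H$ is $\Gamma$-invariant. Its eigenspaces are $E^g_m$ and $E^{-g}_m$, and $F$ restricts to $2F^g_\bt$ and $2F^{-g}_\bt$ on them. So the fixed set of $\rho$ in $U(\pm F)$ is
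\[
U(\pm F^g_\bt)\sqcup U(\pm F^{-g}_\bt).
\]
Smith's inequality \cite[Ch.~III]{Br} says that the total mod $2$ Betti number of the fixed set of a smooth involution is at most that of the manifold. By Lemma~\ref{lem:duality} and $\dim E=\dim E^g_m+\dim E^{-g}_m$, we get
\[
N^{g^2}(2t)\mp\nu^{g^2}(2t)\ge N^g(t)+N^{-g}(t)\mp\bigl(\nu^g(t)+\nu^{-g}(t)\bigr).
\]
The two choices of sign together give the theorem.\hfill$\square$

\section{Central symmetry and the proof of Theorem \ref{thm:central}}\label{sec:central}

In this section $k=2$, so $\zeta=-1$. Let $I$ be the interval of Theorem~\ref{thm:intervals}.

\subsection{The index on long intervals}

\begin{lemma}\label{lem:formula}
For each $p\ge0$, the function $\nu^1(t)-2\sum_{a=1}^r\fl{t/A_a}$ is constant on the generic times in $2^pI$.
\end{lemma}

\begin{proof}
A solution of $\phi^Tz=-z$ lies on a symmetric orbit. So the circles for $g=-1$ come from the $y_a$, at the levels $(l+\frac12)A_a$. By Theorem~\ref{thm:intervals}(2) and Lemma~\ref{lem:crossing}(3), the function
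\[
\textstyle\nu^{-1}(t)-2\sum_a\fl{t/A_a+\frac12}
\]
is constant on $2^pI$ for $p\ge1$. For $p=0$, both this function and the one in the statement are constant because $I$ misses $\Sp$. The lemma follows by induction on $p$ from Theorem~\ref{thm:intervals}(3) and the identity $\fl{2s}=\fl s+\fl{s+\frac12}$.
\end{proof}

By Lemma~\ref{lem:basic}(2) and (3), $\nu^1$ is not constant on any sufficiently long interval. Hence $r\ge1$.

Suppose $A_a/A_b$ is rational for some $a\ne b$. Then $2^pI$ contains a common multiple of $A_a$ and $A_b$ for large $p$, and $\nu^1$ jumps by at least $4$ there. This contradicts Lemma~\ref{lem:crossing}(1), so the periods are pairwise incommensurable.

\subsection{A common return time}

Fix $0<\epsilon<A_*/4$. Consider the times $T$ which are at distance less than $\epsilon$ from a multiple of the period of \emph{every} closed orbit. These include the return times of a linear flow on a torus to a neighbourhood of the origin, so they have bounded gaps. We can therefore choose such a $T$ with $[T-4\epsilon,T+4\epsilon]\subset2^pI$ for some $p\ge1$. The time $T-\epsilon$ and all times in $[T+\epsilon,T+3\epsilon]$ are generic. Lemma~\ref{lem:formula} gives
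\[
\nu^1(T+\epsilon)-\nu^1(T-\epsilon)=2r.
\]
Choose non-torsion elements $x\in M^1(\epsilon-T)$ and $x'\in M^1(T+\epsilon)$ of maximal height. By Lemma~\ref{lem:basic}(2), their heights add up to $2r$. So $xx'\in M^1(2\epsilon)$ is non-torsion of height $2r-n$. Since $\nu^1(2\epsilon)=n$, we obtain $r\le n$. This completes the proof of (1).

Now suppose $r=n$. The module $M^1(2\epsilon)$ is torsion-free, so $xx'=\one_{2\epsilon}$. Apply Lemma~\ref{lem:factor} with $t=T+\epsilon$, with $2\epsilon$ in place of $\epsilon$, and with $c=C=2\epsilon$. It shows that $M^1(T+\epsilon)\to M^1(T+3\epsilon)$ kills torsion. This map is an isomorphism, so $N^1(T+\epsilon)=0$.

We also have $N^{-1}(T+\epsilon)=0$, by Theorem~\ref{thm:intervals}(2). By Theorem~\ref{thm:intervals}(1), $\mathcal N$ then vanishes at all positive generic times. By Lemma~\ref{lem:crossing}(3) and (2), each positive level in $\Sp^1$ has exactly one circle, and it comes from a symmetric orbit. Thus every closed orbit is symmetric, which proves (3).

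\subsection{Indices of the symmetric orbits}

Fix $a$, and let $\gamma_l$ be the circle of $y_a$ at level $lA_a$, for $g=1$. Put
\[
\textstyle D(l)=\mu(\gamma_l)-2\sum_b\fl{lA_a/A_b}.
\]
If $T=lA_a$ lies in $2^pI$, then $\nu^1$ jumps by $2$ at $T$, and $\gamma_l$ is the only circle at that level coming from a symmetric orbit. So $\mu(\gamma_l)=\nu^1(T^+)-1$ by Lemma~\ref{lem:crossing}(2). By Lemma~\ref{lem:formula}, $D$ is constant on arbitrarily long blocks of consecutive integers.

Define the sawtooth function by $2\fl s=2s-1+\saw(s)$. Lemma~\ref{lem:iterate}(1) gives, for some $\kappa\in\R$ and irrational $\theta_j$,
\[
\textstyle D(l)=r-1+\kappa l+\sum_j\saw(l\theta_j)-\sum_{b\ne a}\saw(lA_a/A_b).
\]
By Lemma~\ref{lem:average}, $D(l)=r-1$ for all $l\ge1$. Together with Lemma~\ref{lem:rs}, this proves (2).\hfill$\square$

\section{Rotational symmetry and the proof of Theorem \ref{thm:lower}}\label{sec:lower}

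Now $k\ge4$, and $I$ is the interval of Theorem~\ref{thm:intervals} for this $k$. The curve $\zeta y_a$ is a symmetric closed orbit of period $A_a$. These periods are distinct by Theorem~\ref{thm:central}(1), so $\zeta y_a=y_a$. Conversely, a solution of $\phi^Tz=\zeta z$ lies on a $\Gamma$-invariant orbit, and such an orbit is symmetric.

So the circles for $g=\zeta$ at positive levels come from the $y_a$, at the levels $(l+\beta_a)A_a$ with $l\ge0$. The number of them at levels in $(0,t]$ is
\[
\textstyle P(t)=\sum_a\bigl(\fl{t/A_a-\beta_a}+1\bigr).
\]
Lemmas~\ref{lem:basic}(1) and \ref{lem:crossing}(1) give $\nu^\zeta(t)\le2P(t)$ for all generic $t>0$.

Let $\gamma_l$ be the circle of $y_1$ at level $T_l=(l+\beta_1)A_1$, and put
\[
D(l)=2P(T_l)-1-\mu(\gamma_l).
\]
On $2^pI$ with $p\ge1$ we have $N^\zeta=0$. By Lemma~\ref{lem:crossing}(3) and (2), the function $2P-\nu^\zeta$ is constant there, and
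\[
D(l)=2P(T_l^+)-\nu^\zeta(T_l^+)\ge0\qquad\text{for }T_l\in2^pI.
\]
Thus $D$ is constant and non-negative on arbitrarily long blocks of consecutive integers.

On the other hand, expanding the integer parts gives
\[
2P(T_l)-1=\sum_a(1-2\beta_a)+2T_l\sum_a\frac1{A_a}+\sum_{a\ne1}\saw\Bigl(\frac{T_l}{A_a}-\beta_a\Bigr).
\]
Subtracting the formula of Lemma~\ref{lem:iterate}(2), we obtain
\begin{align*}
D(l)={}&\sum_a(1-2\beta_a)-n\Bigl(1-\frac2k\Bigr)+\kappa T_l\\
&+\sum_{a\ne1}\saw\Bigl(\frac{T_l}{A_a}-\beta_a\Bigr)-\sum_j\saw\bigl(k(l+\beta_1)\theta_j\bigr)
\end{align*}
for some $\kappa\in\R$. The $\beta_a$ are rational, while the $\theta_j$ and the ratios $A_1/A_a$ for $a\ne1$ are irrational. So each sawtooth has an irrational frequency in $l$, and its argument is never an integer. By Lemma~\ref{lem:average}, $\kappa=0$ and $D$ is identically equal to $\sum_a(1-2\beta_a)-n(1-2/k)$. This number is therefore non-negative.\hfill$\square$

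\appendix

\section{Index computations}\label{sec:index}

We write $\mu_{RS}$ for the Robbin--Salamon index \cite{RS} of a path of symplectic matrices. It is additive under concatenation and invariant under homotopies with fixed endpoints. For a path with regular crossings, it is the sum of the signatures of the crossing forms, with the endpoints weighted by $\frac12$.

\begin{lemma}\label{lem:rs}
Let $\gamma$ be a circle at level $T\in\Sp^g$ through $z$, and let $\Phi(s)=d\phi^s_z$ for $s\in[0,T]$. Then $\mu(\gamma)=\mu_{RS}(g^{-1}\Phi)$. For $g=1$ this is the Conley--Zehnder index of the iterated orbit.
\end{lemma}

\begin{proof}
Up to a factor of $2$, the Hessian is the function \eqref{eq:F} formed from the linearizations of the $m$ steps along the orbit. Switch these steps on one after another, starting from $m$ identity maps. This gives a path of quadratic forms $q_s$, $s\in[0,T]$, with $\ker q_s\cong\ker(g^{-1}\Phi(s)-1)$. By the Hamilton--Jacobi equation, the restriction of $\partial_sq_s$ to this kernel is a negative multiple of the crossing form.

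The same holds after perturbing $\Phi$, with fixed endpoints, to make its crossings regular. This does not change $\sign q_T$, since the nullity stays constant. Hence $\mu_{RS}(g^{-1}\Phi)=\frac12(\sign q_0-\sign q_T)$. The substitution $v_j\mapsto(-1)^jv_j$ reverses the sign of $q_0$ on the space of sequences, so $\sign q_0=0$.

For the last claim, $T\C^n$ splits along $\Sigma$ into the contact distribution and the span of the radial and Reeb fields. The linearized flow preserves the splitting and both fields.
\end{proof}

We use the standard iteration formula \cite[Ch.~8]{Lo}. Let $\Psi$ be a symplectic path with $\Psi(0)=1$ and $\Psi(s+1)=\Psi(s)\Psi(1)$. Suppose that $\Psi(1)$ is the direct sum of the identity on a plane and a map with no root of unity as an eigenvalue. Then there are $\kappa\in\R$ and finitely many irrational $\theta_j$ with
\begin{equation}\label{eq:iteration}
\textstyle\mu_{RS}(\Psi|_{[0,l]})=\kappa l+\sum_j\saw(l\theta_j)\qquad(l\ge1).
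\end{equation}

\begin{lemma}\label{lem:iterate}
Let $y$ be a closed orbit of period $A$. In each case below there are $\kappa\in\R$ and irrational $\theta_j$, independent of the level, such that:
\begin{enumerate}
\item for $g=1$, the circle of $y$ at level $lA$ has $\mu=\kappa l+\sum_j\saw(l\theta_j)$,
\item for $g=\zeta$ and $\Gamma$-invariant $y$, the circle of $y$ at level $T$ has
\[
\textstyle\mu=n(1-2/k)+\kappa T+\sum_j\saw(kT\theta_j/A).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is \eqref{eq:iteration} for $\Psi(s)=\Phi(sA)$.

In case (2), $\Gamma$ acts freely on $y$, so $\phi^{A/k}z=e^{2\pi ib}z$ for some $b\in(0,1)$ with $e^{2\pi ib}\in\Gamma$. By equivariance and nondegeneracy, the path $\Psi(s)=e^{-2\pi ibs}\Phi(sA/k)$ satisfies the hypotheses of \eqref{eq:iteration}. The level is $T=lA/k$, where $bl=L+1/k$ for an integer $L\ge0$.

The path $\Psi|_{[0,l]}$ is homotopic, with fixed endpoints, to the scalar path $e^{-2\pi is}$, $s\in[0,bl]$, followed by $\zeta^{-1}\Phi|_{[0,T]}$. The scalar path has index $-n(2L+1)$. Therefore
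\[
\mu=\mu_{RS}(\Psi|_{[0,l]})+2nbl+n(1-2/k),
\]
and \eqref{eq:iteration} gives the claim.
\end{proof}

\begin{lemma}\label{lem:average}
Let $D(l)=c+\kappa l+\sum_j\pm\saw(l\theta_j+\varphi_j)$ for $l\ge1$. Assume that the sum is finite, each $\theta_j$ is irrational, and no $l\theta_j+\varphi_j$ is an integer. If $D$ is constant on arbitrarily long blocks of consecutive integers, then $\kappa=0$ and $D(l)=c$ for all $l\ge1$.
\end{lemma}

\begin{proof}
The sum is bounded, so $\kappa=0$. Fix $l_0,l_1\ge1$ and $\epsilon>0$. The integers $l'\ge0$ for which every $l'\theta_j$ is within $\epsilon$ of an integer have bounded gaps. So we can choose such an $l'$ with $l_0+l'$ and $l_1+l'$ in one block, and then $D(l_0+l')=D(l_1+l')$. The function $\saw$ is periodic and is continuous away from $\Z$. Letting $\epsilon\to0$ gives $D(l_0)=D(l_1)$, so $D$ is constant. By Weyl's equidistribution theorem each sawtooth has mean zero, so the constant is $c$.
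\end{proof}

\end{document}
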